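\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\psl}{\mathrm{PSL}(2,\mathbb R)}
\newcommand{\MCG}{\operatorname{MCG}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Mns}{\mathcal M^s_n}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\textbf{Goldman's conjecture for type-preserving representations: a proof and an exception}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a punctured surface of genus $g\geqslant 2$, we determine the components of the type-preserving $\psl$-character variety on which the mapping class group acts ergodically. They are all the components except the two Teichm\"uller components and the components of totally hyperbolic representations found by Ryu. On Ryu's components Goldman's conjecture is false: there is an equivariant map to the Teichm\"uller space of the surface with one puncture filled in. The main step answers Bowditch's question for generic representations of punctured surfaces of any genus.
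\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geqslant2$. Goldman \cite{G88} showed that the components of its $\psl$-character variety are indexed by the Euler class $e$, with $|e|\leqslant 2g-2$. The two extreme values give copies of Teichm\"uller space. He conjectured \cite{G06} that the mapping class group acts ergodically on the other components. Bowditch \cite[Question C]{B} asked whether a non-elementary representation under which all simple closed curves are hyperbolic must be Fuchsian. Except for $(g,e)=(2,0)$, March\'e and Wolff \cite{MW} reduced the conjecture to an almost everywhere answer to this question. By this route Lin \cite{L} recently proved the conjecture for $g\geqslant3$ and $e=0$, and Wan \cite{W} proved it for $g\geqslant 3$ and $0<|e|\leqslant g-1$.
\smallskip

We consider an oriented surface $\Sigma=\Sigma_{g,p}$ with $p\geqslant1$ punctures and Euler characteristic $\chi<0$. A representation $\rho:\pi_1(\Sigma)\to\psl$ is \emph{type-preserving} if the loops around the punctures have parabolic images. It has a relative Euler class $n\in\mathbb Z$ and a sign $s\in\{\pm1\}^p$, which records the conjugacy classes of these parabolic elements. Let $p_\pm$ be the number of entries $\pm1$ in $s$. For $g\geqslant1$, Ryu and Yang \cite{RY} proved that the components of the space of type-preserving representations correspond to the pairs $(n,s)$ with
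\begin{equation}\label{MW}
\chi+p_+\leqslant n\leqslant-\chi-p_-.
\end{equation}
Let $\Mns$ be the space of conjugacy classes of non-elementary representations in the component $(n,s)$. The pure mapping class group $\MCG(\Sigma)$ acts on $\Mns$ and preserves its symplectic measure. The components with $|n|=-\chi$ are the Teichm\"uller components, and Goldman's conjecture in this setting predicts ergodicity on all the others. Yang \cite{Y} confirmed it for $\Sigma_{0,4}$.

We call $(n,s)$ \emph{exceptional} if
\[
p_-=1\ \text{ and }\ n=-\chi-1,\qquad\text{or}\qquad p_+=1\ \text{ and }\ n=\chi+1 .
\]
Extending examples of Yang, Ryu \cite{R} showed that almost every representation in an exceptional component is \emph{totally hyperbolic}, that is, it sends all non-peripheral simple closed curves to hyperbolic elements. For $g\geqslant 2$, when both inequalities in \eqref{MW} are strict, Joshi and Ryu \cite{JR} proved ergodicity on the set of classes in $\Mns$ that are not totally hyperbolic. They left open whether this set has full measure, and what happens when \eqref{MW} has an equality. We settle both questions.

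\begin{theorem}\label{main}
Let $g\geqslant2$ and $p\geqslant1$, and let $(n,s)$ satisfy \eqref{MW}. Then $\MCG(\Sigma)$ acts ergodically on $\Mns$ if and only if $|n|\neq-\chi$ and $(n,s)$ is not exceptional.
\end{theorem}

The main step is an answer to Bowditch's question which holds in every genus.

\begin{theorem}\label{bowditch}
Let $p\geqslant1$ and $\Sigma\neq\Sigma_{0,3}$. Let $\rho$ be a totally hyperbolic type-preserving representation whose restriction to every embedded pair of pants is irreducible. Then $\rho$ is Fuchsian, or its Euler class and sign form an exceptional pair.
\end{theorem}

The failure of ergodicity on the exceptional components has a geometric cause. For such a component, let $\overline\Sigma$ be obtained from $\Sigma$ by filling in the negative puncture if $n>0$, and the positive puncture if $n<0$. We write $\ell$ for translation length.

\begin{theorem}\label{exception}
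Let $g\geqslant2$ and let $(n,s)$ be exceptional. For almost every $[\rho]\in\Mns$ there is a unique point $\Pi(\rho)$ in the Teichm\"uller space of $\overline\Sigma$ such that
\[
\ell_{\Pi(\rho)}(\bar\gamma)=\inf\big\{\ell(\rho(\gamma))\ \big|\ \gamma\subset\Sigma\text{ is simple and isotopic to }\bar\gamma\text{ in }\overline\Sigma\big\}
\]
for all non-peripheral simple closed curves $\bar\gamma\subset\overline\Sigma$. The map $\Pi$ is measurable and equivariant, and the preimage of every non-empty open set has positive measure.
\end{theorem}

\begin{remark}\rm
To prove Theorem \ref{bowditch} we minimize energy and analyze nodal limits. For closed surfaces this method was developed by Deroin and Tholozan \cite{DT} and by Lin \cite{L}, who used it to construct branched hyperbolic structures. The cancellation of folds in Lemma \ref{fold} is a version of Lin's collar surgery, and moving branch points is a standard operation \cite{CDF}. The new point is that a branch point can be driven into a cusp. This produces a boundary loop whose holonomy is close to the identity, and such a loop almost always yields an elliptic simple closed curve. Section \ref{sec_exc} uses an oriented tree in the spirit of \cite{B,Y}, and Section \ref{sec_ext} uses the twist flow method of \cite{GX,MW}.
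\end{remark}

\begin{remark}\rm
We make no claim about closed surfaces or about ergodicity in genus $0$ and $1$. For $g\geqslant2$, the representations excluded by the irreducibility hypothesis of Theorem \ref{bowditch} form a null set, on which we do not decide Bowditch's question.
\end{remark}

Section \ref{sec_prelim} fixes notation and collects known results. Section \ref{sec_outline} reduces Theorem \ref{main} to three statements. Theorem \ref{bowditch} is proved in Sections \ref{sec_small} and \ref{sec_energy}, and Theorem \ref{exception} in Section \ref{sec_exc}. The remaining extremal components are treated in Section \ref{sec_ext}.

\section{Preliminaries}\label{sec_prelim}

A \emph{curve} is an essential non-peripheral simple closed curve. A \emph{handle} is an embedded one-holed torus. A \emph{hole} of a subsurface is a puncture or a boundary component, and loops run counterclockwise around holes. When the representation is understood, a loop and its image are denoted by the same letter. Non-elliptic elements of $\psl$ are represented by matrices of trace at least $2$, and $A^0$ is the traceless part of a matrix $A$.

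\subsection{Elements close to a parabolic}

For a real $2\times2$ matrix $A$ and $u\in\R^2$, put
\[
Q_A(u)=\det(Au,u),\qquad N_u(x)=\det(u,x)\,u .
\]
The quadratic form $Q_A$ determines $A^0$ and depends only on $A^0$. If $\det A=1$, its discriminant is $(\tr A)^2-4$, and its zeros are the fixed points of $A$ in $\R\cup\{\infty\}$. A non-elliptic $A$ moves $[u]$ \emph{forward} if $Q_A(u)>0$, and \emph{backward} if $Q_A(u)<0$. For $u\ne0$, the elements $I+N_u$ and $I-N_u$ are the \emph{positive} and \emph{negative} parabolics, and we call $-N_u$ a \emph{negative nilpotent}. For $A,C$ of determinant $1$ we have $Q_{A^{-1}}=-Q_A$, $Q_{CAC^{-1}}(Cu)=Q_A(u)$, and
\begin{gather}
\tr(AN_u)=-Q_A(u),\qquad \tr\big((I-N_u)(I-N_w)\big)=2-\det(u,w)^2,\label{trN}\\
Q_{AC}(u)=\mu\, Q_A(u)\quad\text{and}\quad Q_{CA}(u)=\mu^{-1}Q_A(u)\qquad\text{if }Cu=\mu u.\label{eig}
\end{gather}

For $t\geqslant0$ let $H_t=\left[\begin{smallmatrix}0&1\\ t^2&0\end{smallmatrix}\right]$, so that $H_0=N_{e_1}$. The element $\exp H_t$ has length $2t$, and the points it moves forward form the interval $J_t=(-1/t,1/t)$. A traceless matrix $H$ close to $H_0$ with $\det H\leqslant0$ becomes $H_t$, with $t$ small, in the basis $(He_2,e_2)$. So it is conjugate to $H_t$ by an element close to $I$. We call this the \emph{normal form}.

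Let $X$ be traceless, and write $Q_X(z,1)=b+az+kz^2$. The quantities
\[
m=k-t^2b=-\tr(XH_t),\qquad \Delta=a^2-4bk
\]
do not change when $X$ is conjugated by $\exp(\tau H_t)$. The coefficient $b$ becomes
\begin{equation}\label{btau}
b(\tau)=\cosh^2(t\tau)\,Q_X(z,1),\qquad z=-\tanh(t\tau)/t,
\end{equation}
where $z=-\tau$ if $t=0$. As $\tau$ runs over $\R$, the point $z$ runs over $J_t$.

\begin{lemma}\label{twist}
Let $0\leqslant t\leqslant1$ and $0<|r|\leqslant1$. If $Q_X$ has a zero in $J_t$, then $X$ is conjugate by a power of $\exp(rH_t)$ to a matrix of norm at most $K(|m|+\sqrt\Delta)$, where $K$ is universal.
\end{lemma}
\begin{proof}
Choose $\tau$ with $b(\tau)=0$. The corresponding conjugate has $k=m$ and $a^2=\Delta$. Replacing $\tau$ by the nearest multiple of $r$ changes the norm by a bounded factor.
\end{proof}

\subsection{The relative Euler classes}

The universal cover of $\psl$ acts on the universal cover $\R$ of the circle, and its center is generated by $\mathbf z:x\mapsto x+1$. The \emph{preferred lift} of a non-elliptic element is its lift with a fixed point. Let $\rho$ be a representation of a surface $Z$ whose holes $c_i$ are non-elliptic, the identity being allowed. Then $e(\rho)$ is defined by $\prod[\tilde a_i,\tilde b_i]\prod\tilde c_i=\mathbf z^{e(\rho)}$, using the preferred lifts of the $c_i$. We use the following facts; see \cite{G88,BIW}, and \cite{K} for the triangle count.

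\begin{enumerate}[(E1)]
\item The class $e$ is locally constant among such representations. It is additive under cutting along non-elliptic curves, and is unchanged when a hole with trivial holonomy is capped off. It vanishes for elementary representations. Conjugation by a reflection changes the sign of $e$ and of every parabolic.
\item We have $|e|\leqslant\max(0,-\chi(Z))$. If $\chi(Z)<0$, then $e=-\chi(Z)$ exactly for holonomies of hyperbolic structures compatible with the orientation, which we call \emph{positive Fuchsian}. Their cusps are positive, and each hole moves the fixed points of all other holes, and of its own other conjugates, forward. A pair of pants has $e=0$ if and only if its three boundary matrices multiply to $I$.
\item The number $2\pi e$ is the signed area of an equivariant map to $\Hy$ that is standard near the holes. In particular, take an ideal triangulation of $Z$ and choose a fixed point for each hole. Then $2e$ is the sum of the orientation signs of the resulting triples of points.
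\end{enumerate}

The rotation number $\rot$, normalized by $\rot\mathbf z=1$, is monotone for the pointwise order. It is an integer exactly on lifts of non-elliptic elements. Suppose that $w$ is a product of $h$ commutators, of $k$ preferred lifts, and of any number of further preferred lifts of negative parabolics. The last factors are at most the identity, so the Milnor--Wood inequality \cite{Wood,EHN} gives
\begin{equation}\label{rot}
\rot w\leqslant 2h+k-1\qquad\text{if }2h+k\geqslant1 .
\end{equation}

\begin{lemma}\label{extremal}
Let $g\geqslant2$, and let $\rho$ be type-preserving with $n=-\chi-p_-$.
\begin{enumerate}[(1)]
\item Every handle is positive Fuchsian, so every non-separating curve is hyperbolic.
\item An elliptic curve bounds a disc all of whose punctures are negative. This disc contains a curve of trace in $(-2,2]$ that encloses exactly two of them.
\end{enumerate}
\end{lemma}
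\begin{proof}
A separating curve splits the relation as $w_1w_2=\mathbf z^n$, so $\rot w_1+\rot w_2=n=2g-2+p_+$. If neither side is a disc with only negative punctures, then \eqref{rot} applies to both sides, and the two bounds add up to $n$. Both are then equalities, so the curve is not elliptic. For a handle we get $e=1$, which proves (1).

If the first side is such a disc and the curve is elliptic, then \eqref{rot} for $w_2$ gives $\rot w_1>-1$. The product of the first two factors of $w_1$ lies between $w_1$ and the identity. Its rotation number is thus in $(-1,0]$, so its trace exceeds $-2$. Its trace is at most $2$ by \eqref{trN}.
\end{proof}

\subsection{Auxiliary lemmas}

\begin{lemma}[Hedlund \cite{H}]\label{hedlund}
Let $\Gamma$ be a lattice in $\psl$, and let $u\neq0$ be a vector that is not fixed by a parabolic element of $\Gamma$. Then $\Gamma u$ is dense in $\R^2/\pm$.
\end{lemma}

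\begin{lemma}[{\cite[Theorem 5.2.1]{G03}}]\label{torus}
A representation of a one-holed torus with $2<\tr[A,B]<18$ sends some curve to a non-hyperbolic element.
\end{lemma}

Let $\Omega$ be the open set of elements $w$ of the universal cover such that $0<\rot w\leqslant1$ and $w(x)<x+1$ for some $x$. It contains the lifted commutator of every positive Fuchsian handle.

\begin{lemma}[{\cite[Theorem 7.1]{G88}, \cite[Lemma 2.9]{RY}}]\label{comm}
Over $\Omega$, the lifted commutator map on $\psl^2$ is a surjective submersion with connected fibers.
\end{lemma}

We call $\rho$ \emph{generic} if every curve is hyperbolic or elliptic of infinite order, and every embedded pair of pants has irreducible image. For $g\geqslant2$ the generic classes have full measure in $\Mns$ \cite[Lemma 3.5 and Section 6]{JR}.

On the open set where a separating curve $\gamma$ is elliptic, the \emph{twist flow} $\Phi_\tau$ conjugates one side by the rotation of angle $\tau$ about the fixed point of $\gamma$. It is the Hamiltonian flow of a function of $\tr\gamma$. On almost every orbit the Dehn twist acts as an irrational rotation. This gives the following lemma.

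\begin{lemma}[\cite{GX,MW}]\label{flow}
For $g\geqslant 2$, every $\MCG(\Sigma)$-invariant measurable function on $\Mns$ is invariant almost everywhere under $\Phi_\tau$.
\end{lemma}

Finally, let $c$ be a hole of $Z$ and let $h\in\pi_1(Z)$. Dragging $c$ around a loop gives a homeomorphism of $Z$, which we call the \emph{push of $c$ along $h$}. It acts trivially on $\pi_1(Z)$ modulo the normal closure of $c$, and it conjugates $c$ by an element congruent to $h$. Suppose that $\rho$ lies in a bounded set and $\|\rho(c)^0\|=\eps$ is small. Then a fixed push moves each generator by $O(\eps)$. It conjugates $\rho(c)$ by $\rho(h)+O(\eps)$, and every other hole by $I+O(\eps)$.

\section{Outline of the proof of Theorem \ref{main}}\label{sec_outline}

We use the main theorem of Joshi and Ryu in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{JR}}]\label{JR}
Let $g\geqslant2$ and $\chi+p_+<n<-\chi-p_-$. Then $\MCG(\Sigma)$ acts ergodically on the set of classes in $\Mns$ that are not totally hyperbolic.
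\end{theorem}

Besides Theorems \ref{bowditch} and \ref{exception}, we need one more statement. Its proof uses Theorem \ref{bowditch}.

\begin{proposition}\label{ext}
Let $g\geqslant2$, $p_-\geqslant2$ and $n=-\chi-p_-$. Then $\MCG(\Sigma)$ acts ergodically on $\Mns$.
\end{proposition}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
On the Teichm\"uller components the systole is an invariant function that is not constant almost everywhere. On an exceptional component the same holds for the systole of $\Pi(\rho)$, by Theorem \ref{exception}.

Consider any other component. By Theorem \ref{bowditch}, no generic class in it is totally hyperbolic. If both inequalities in \eqref{MW} are strict, Theorem \ref{JR} gives ergodicity on $\Mns$. Otherwise, after conjugating by a reflection, we have $n=-\chi-p_-$ with $p_-\geqslant2$, and Proposition \ref{ext} applies.
\end{proof}

\section{A small hole forces a Fuchsian limit}\label{sec_small}

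In this section $Z$ is a surface with holes and $\chi(Z)<0$. The representations $\rho_j$ of $\pi_1(Z)$ send all curves and all holes to hyperbolic or parabolic elements. We assume that $\rho_j\to\sigma$, and that $\sigma$ sends each hole to a parabolic element or to the identity. We pass to subsequences freely.

A hole $c$ is \emph{small} if $\sigma(c)=I$. Its \emph{size} is $\eps_j=\|\rho_j(c)^0\|$, and its \emph{direction} is $X=\lim\rho_j(c)^0/\eps_j$. Let $\overline Z$ be $Z$ with all small holes capped off. Then $\sigma$ is a representation of $\pi_1(\overline Z)$ with no elliptic curves.

\begin{proposition}\label{small}
Suppose that $e(\sigma)>0$ and that $c$ is a small hole. Then
\begin{enumerate}[(1)]
\item the direction of $c$ is a negative nilpotent;
\item $c$ is the only small hole;
\item $\sigma$ is positive Fuchsian on $\overline Z$.
\end{enumerate}
\end{proposition}

The image $\Gamma$ of $\sigma$ is dense or a lattice. Indeed, it is non-elementary by (E1), so it is dense or discrete. In the discrete case, (E3) shows that $2\pi e(\sigma)$ is the area of $\Hy/\Gamma$ times the degree of a proper map $\overline Z\to\Hy/\Gamma$, so the area is finite.

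The next lemma enlarges a small hole to a prescribed parabolic.

\begin{lemma}\label{expand}
Let $c$, $\delta$ and $A\in\{c\delta,\delta c\}$ bound a pair of pants. Suppose that $\sigma(\delta)\ne I$, and let $u$ be an eigenvector of $\sigma(\delta)$. Let $J\subset\R$ be an open interval containing a non-zero value of $Q_X$. After precomposing the $\rho_j$ with a fixed push of $c$, there are integers $N_j$ with
\[
\rho_j(A^{N_j}cA^{-N_j})\longrightarrow I+\kappa N_u\qquad\text{for some }\kappa\in J .
\]
\end{lemma}
\begin{proof}
The push along $h$ leaves the limit $\sigma$ unchanged, and replaces $\rho_j(c)^0$ by $\eps_j(X^h+o(1))$, where $X^h=\sigma(h)X\sigma(h)^{-1}$.

Suppose that $\sigma(\delta)$ is hyperbolic. We may assume that $u$ is attracting, since otherwise we can use negative powers of $A$. Let $u'$ be the repelling eigenvector with $\det(u,u')=1$. Put $\ell_j=\ell(\rho_j(A))$ and $N_j=\lfloor\log(1/\eps_j)/\ell_j\rfloor$. We may assume that $\eps_je^{N_j\ell_j}\to M>0$. A push changes $\ell_j$ by $O(\eps_j)$, and $N_j\eps_j\to0$, so $M$ does not depend on the push. The component of $X^h$ along $N_u$, in the eigenbasis of $\operatorname{Ad}\sigma(\delta)$, is $Q_{X^h}(u')$. Conjugation by $A^{N_j}$ multiplies the corresponding component by $e^{N_j\ell_j}$ and does not increase the other two. The limit is therefore $I+\kappa N_u$, where
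\[
\kappa=M\,Q_X\big(\sigma(h)^{-1}u'\big).
\]
The orbit $\Gamma u'$ is dense in $\R^2/\pm$, by Lemma \ref{hedlund} if $\Gamma$ is a lattice. So we can choose $h$ with $\kappa\in J$.

Suppose that $\sigma(\delta)$ is parabolic. Choose a non-zero $\kappa\in J$ that is a value of $Q_X$. The $\Gamma$-orbit of $[u]$ is dense in the circle, so after a push $Q_X(u)$ has the sign of $\kappa$. After rescaling $u$ we may use the normal form, with $u=e_1$, $\rho_j(A)=\exp(\pm H_{t_j})$ and $t_j\to0$. Apply \eqref{btau} to $\rho_j(c)^0$. We have $b(0)\to0$. For large $j$, the function $b(\tau)$ tends to infinity with the sign of $\kappa$ as $\tau\to\infty$. Hence $b(\tau_j)=\kappa$ for some $\tau_j$. There, $k=m+t_j^2\kappa\to0$ and $a^2=\Delta+4\kappa k\to0$, so the conjugates tend to $\kappa N_u$. Replacing $\tau_j$ by the nearest integer does not change this limit, because $\exp(\tau H_0)$ commutes with $N_u$.
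\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $\gamma$ and $\delta$ be two boundary loops of a pair of pants in $\overline Z$. Suppose that $\sigma(\delta)\neq I$, and let $u$ be an eigenvector of it. Place the hole $c$ in this pair of pants, between $\gamma$ and $\delta$. Then the loops $\gamma A^NcA^{-N}$ of Lemma \ref{expand} are simple, so they are not elliptic. By \eqref{trN}, the limit of their traces is $\tr\gamma-\kappa Q_\gamma(u)$, where $\gamma$ stands for $\sigma(\gamma)$. If $Q_X$ took a value with the sign of $Q_\gamma(u)\ne0$, we could choose $J$ so that this limit lies in $(-2,2)$. Hence
\begin{equation}\label{sign}
Q_X(w)\,Q_\gamma(u)\leqslant0\qquad\text{for all }w\in\R^2 .
\end{equation}

(1) Since $e(\sigma)>0$, any pants decomposition of $\overline Z$ contains a positive Fuchsian pair of pants. There $Q_\gamma(u)>0$, so $Q_X\leqslant0$. As $X$ is a limit of matrices with real eigenvalues, it is a negative nilpotent.

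(2) Suppose that $c'$ is another small hole, with size $\eps_j'\geqslant\eps_j$ and direction $X'$. Let $\delta$ and $u$ come from a positive Fuchsian pair of pants. By (1), after a push of $c'$ we have $Q_{X'}(u)<0$. Place $c'$ outside the pair of pants bounded by $c,\delta,A$, with $c'c$ simple. Apply Lemma \ref{expand} to $c$ with $\kappa<0$; this does not change $X'$. The simple loop $c'A^{N_j}cA^{-N_j}$ has trace
\[
\tfrac12\tr c'\tr c+\eps'_j\big(\kappa\tr(X'N_u)+o(1)\big)=2-\eps_j'\big(\kappa\,Q_{X'}(u)+o(1)\big).
\]
It is elliptic for large $j$, a contradiction.

(3) We claim that every pair of pants in $\overline Z$ is positive Fuchsian or has abelian image. By (1) and \eqref{sign}, we always have $Q_\gamma(u)\geqslant0$. This excludes $e=-1$. If $e=0$, the boundary matrices satisfy $\gamma\delta\eta=I$, so $Q_\gamma(u)$ and $Q_\eta(u)$ are negative multiples of each other by \eqref{eig}. Both therefore vanish. Thus the non-trivial boundary elements all have the same fixed points, which proves the claim.

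Suppose that (3) fails. Then a pants decomposition of $\overline Z$ contains an abelian pair of pants $P_0$ that is adjacent to a positive Fuchsian one $P_1$ along a curve $A$. Let $B,C$ and $D,E$ be their other boundary loops, ordered so that $BCDE=1$.

If $\sigma(B)$ and $\sigma(C)$ are non-trivial, they have the same fixed points as $\sigma(A)$, so they commute with neither $\sigma(D)$ nor $\sigma(E)$. The curve $CD$ then cuts $P_0\cup_AP_1$ into two non-abelian pairs of pants. Their Euler classes add up to $2$, whereas those of $P_0$ and $P_1$ add up to $1$. This is impossible.

So we may assume $\sigma(B)=I$, and then $B$ is a curve in $\overline Z$. Some component of $\overline Z\setminus B$ has positive Euler class. Lift $B$ to $Z$ so that $c$ lies in this component. This subsurface has two small holes, which contradicts (2).
\end{proof}

By symmetry, Proposition \ref{small} also holds with all signs reversed.

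\section{Totally hyperbolic representations are Fuchsian or exceptional}\label{sec_energy}

In this section we prove Theorem \ref{bowditch}. We fix $\rho$ as in that theorem.

\subsection{Configurations of least energy}

A \emph{configuration} consists of the following data.
\begin{itemize}
\item A multicurve, possibly empty. Its components are the \emph{nodes}, and it cuts $\Sigma$ into \emph{pieces} of negative Euler characteristic.
\item A sequence $\rho_j$ in the $\MCG(\Sigma)$-orbit of $\rho$. For each piece $Z$, conjugates of $\rho_j|_{\pi_1(Z)}$ are given which converge to a representation $\sigma_Z$. We call these conjugates the \emph{frame} of $Z$.
\item For each piece, a complex structure of finite type on its interior, and a $\sigma_Z$-equivariant $W^{1,2}_{\rm loc}$ map $f_Z$ from its universal cover to $\Hy$, of finite energy.
\end{itemize}
The \emph{energy} of a configuration is the sum of the energies of the $f_Z$, normalized to equal area for conformal maps. Configurations exist: take no nodes, $\rho_j=\rho$, and a map that is isometric on the cusps.

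Any sequence of configurations of bounded energy has a limit configuration along a subsequence. Indeed, after changing the markings, the complex structures converge in the Deligne--Mumford compactification, and we add the pinched curves to the nodes. On each limit piece, compose the maps with suitable isometries. By the Poincar\'e inequality they are then bounded in $W^{1,2}_{\rm loc}$, and so their holonomies are bounded. Rellich's theorem and lower semicontinuity \cite{KS} give an equivariant limit map, and the total energy is at most the lower limit of the energies. A diagonal argument provides the sequence $\rho_j$. In particular there are configurations of least energy, which we call \emph{minimizers}.

In a minimizer, each $f_Z$ is stationary under compactly supported variations of the map and of the complex structure. It is thus harmonic and weakly conformal. So it is constant, holomorphic or antiholomorphic, and we call the piece \emph{constant}, \emph{positive} or \emph{negative} accordingly. Under $\sigma_Z$ no simple loop is elliptic, and finite energy forces every hole to have length zero. Hence each hole is parabolic or trivial, and Section \ref{sec_small} applies to the frames. On a constant piece $\sigma_Z$ fixes a point, so it is trivial.

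On a positive piece, $f_Z$ extends holomorphically over the small holes. At any other hole, normalize the holonomy to be $z\mapsto z\pm1$. Then $e^{2\pi if_Z}$ is a bounded holomorphic function on a punctured disc with winding number $\pm1$. So the sign is $+$, the function has a simple zero at the puncture, and $f_Z$ maps a neighborhood of the puncture isomorphically onto a cusp. By (E3) and the Gauss--Bonnet formula, $e(\sigma_Z)>0$, and $f_Z$ has $-\chi(\overline Z)-e(\sigma_Z)$ branch points on $\overline Z$.

\begin{lemma}\label{branch}
In a minimizer with the largest possible number of nodes, every constant piece is a pair of pants, and $\sigma_Z$ is Fuchsian on $\overline Z$ for every other piece.
\end{lemma}
\begin{proof}
A constant piece can be cut into pairs of pants without changing the energy, which proves the first statement. Let $Z$ be a positive piece; negative pieces are symmetric. If $Z$ has a small hole, we apply Proposition \ref{small}. So suppose that it has none, and that $f_Z$ has a branch point. Fix a cusp of $Z$, with holonomy $z\mapsto z+1$. Using the pulled-back metric, put
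\[
D=\operatorname{dist}\big(\text{branch points},\ \text{the horocycle at height }y\text{ in this cusp}\big)-\log y .
\]
This does not depend on $y$ when $y$ is large.

Consider all minimizers with these nodes in which $Z$ is positive, has the same Euler class, and has no small hole. We claim that $D$ attains its infimum among them. Take a minimizing sequence and a limit configuration. The limit is a minimizer, so it has no new nodes, and the holomorphic maps on $Z$ converge locally uniformly. The limit map is not constant, by (E1). No hole of $Z$ becomes small. Otherwise, a diagonal sequence would give a small hole whose direction is a limit of matrices $+N_u$, against Proposition \ref{small}(1). Near each puncture the functions $e^{2\pi if_Z}$ therefore converge uniformly to a function with a simple zero. So the branch points stay in a compact set and $D$ converges, which proves the claim.

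Take a minimizer that realizes the infimum, and a shortest path from a branch point $x$ to the horocycle. Let $U$ be a small disc around $x$ on which $f_Z$ is a branched cover of a round disc $V$ of radius $r$. The path leaves $U$ at a point $x'$. Let $\vartheta$ be a compactly supported diffeomorphism of $V$ that moves the center a distance $r/2$ towards $f_Z(x')$. Replace $f_Z$ by $\vartheta\circ f_Z$ on the lifts of $U$, and pull back the complex structure. The holonomy and the area are unchanged, so we have a new minimizer. In it, $x$ is at distance $r/2$ from $x'$, so $D$ has decreased. This is a contradiction.
\end{proof}

\subsection{Removing constant pieces and folds}

We call a minimizer \emph{good} if it has no constant piece and $\sigma_Z$ is Fuchsian on $\overline Z$ for each piece.

\begin{lemma}\label{good}
A good minimizer exists.
\end{lemma}
\begin{proof}
We start from Lemma \ref{branch} and remove the constant pieces one at a time. Along a subsequence, one hole $A$ of a constant piece $P$ is the longest, for $\rho_j$, among all holes of constant pieces. It is a node, because $\Sigma\ne\Sigma_{0,3}$, and its length tends to $0$. The boundary matrices of $P$ satisfy $BC=A$.

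Conjugate so that $A=\operatorname{diag}(\mu,\mu^{-1})$, with $\mu>1$ and $\mu\to1$. Since $B=AC^{-1}$ and $2\leqslant\tr B,\tr C\leqslant\tr A$, we have
\begin{equation}\label{diag}
C_{11}-C_{22}=\frac{\tr A\tr C-2\tr B}{\mu-\mu^{-1}}\in[0,\mu-\mu^{-1}].
\end{equation}
The same holds with $B$ and $C$ exchanged. So the diagonal entries of $C$ tend to $1$, and $C_{12}C_{21}\to0$. By irreducibility $C_{12}C_{21}\neq0$. The off-diagonal entries of $B$ have signs opposite to those of $C$. The fixed points of $C$ are the roots of $C_{21}z^2-(C_{11}-C_{22})z-C_{12}$, so by \eqref{diag} one of them has the sign of $C_{21}$. The same is true for $B$. Hence
\begin{equation}\label{sides}
\text{each of the two intervals bounded by the fixed points of $A$ contains a fixed point of $B$ or $C$.}
\end{equation}
There are three possibilities for the piece on the other side of $A$.
\smallskip

\emph{Case 1: it is $P$ itself.} Gluing $P$ along $A$ gives a one-holed torus whose commutator trace tends to $2$. This trace is greater than $2$, since the boundary is not elliptic and $P$ is irreducible. This contradicts Lemma \ref{torus}.
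\smallskip

\emph{Case 2: it is another constant piece.} Let its boundary matrices satisfy $DE=A^{-1}$. The estimates above hold for $D$ and $E$ too. For every $N$, the loops $CA^NDA^{-N}$ and $CA^NEA^{-N}$ are simple; for the second, note that $DED^{-1}=A^{-1}EA$. Since $D_{12}$ and $E_{12}$ have opposite signs, we may assume $C_{21}D_{12}<0$. We have
\[
\tr(CA^NDA^{-N})=C_{11}D_{11}+C_{22}D_{22}+C_{21}D_{12}\,\mu^{2N}+C_{12}D_{21}\,\mu^{-2N}.
\]
As $\mu\to1$, we can choose $N=N_j$ so that the third term tends to $-2$. The product of the last two terms tends to $0$, so the trace tends to $0$. This gives an elliptic curve, a contradiction.
\smallskip

\emph{Case 3: it is a non-constant piece $Z$.} In the frame of $Z$, the element $A$ tends to a parabolic, or it is small with a nilpotent direction by Proposition \ref{small}. In either case we may write $A=\exp(rH_t)$, with $0<|r|\leqslant1$ and $t\to0$. By \eqref{sides} we may assume that $C$ has a fixed point in $J_t$. We have
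\[
|\tr(C^0A)|=\big|\tfrac12\tr A\tr C-\tr B\big|=O(\ell(A)^2)=O(r^2t^2),
\]
so $m=O(|r|t^2)$ for $X=C^0$. Also $\Delta\to0$. By Lemma \ref{twist}, after composing the $\rho_j$ with powers of the Dehn twist along $A$, we have $C\to I$ in the frame of $Z$.

Thus the $\rho_j$ converge on $Z\cup_AP$. The hole $C$ is small there, and capping it off gives back $Z$ and $\sigma_Z$. We delete the node $A$, keep $f_Z$, and put a new puncture at any point of $Z$. This is a minimizer with one constant piece fewer, and its non-constant pieces are still Fuchsian after capping.
\end{proof}

We call a node \emph{small} if it is a small hole on at least one of its two sides.

\begin{lemma}\label{fold}
In a good minimizer, the pieces on the two sides of a node that is not small have the same sign.
\end{lemma}
\begin{proof}
Suppose that a node $A$ joins a positive piece $Z_1$ to a negative piece $Z_2$. The two loops around the corresponding holes are inverse to each other. So, with a suitable orientation, $A$ tends to a positive parabolic in both frames, and we may assume that $\rho_j(A)=\exp H_{t_j}$ in both. The frames then differ by an element $\exp(\tau_jH_{t_j})$ of the centralizer. After Dehn twists along $A$ we have $\tau_j\in[0,1]$, so the $\rho_j$ subconverge on $Z_1\cup_AZ_2$.

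In the limit, both maps send a neighborhood of the node onto the same cusp $\{\operatorname{Im}z>y\}/\mathbb Z$, with opposite orientations. Remove these two neighborhoods, and glue their boundary circles by identifying points with the same image. We obtain a Riemann surface with an equivariant Lipschitz map that is conformal off the seam. This is a configuration whose energy is smaller by $2/y$, a contradiction.
\end{proof}

\subsection{Shrinking a small hole}

Fix a good minimizer that has a small hole. If it has small nodes, let $c$ be a small hole at the longest of them. Otherwise let $c$ be any small hole. After a reflection we may assume that $c$ lies in a positive piece. We will make $c$ smaller and smaller, moving it from piece to piece when necessary.

Let $W_1,\dots,W_r$ be the pieces with $c$ capped off, and let $\sigma_i$ be their limit representations. Let $W_i^c$ be $W_i$ with a new hole $c$. Fix generators of $\pi_1(W_i)$, and lifts of them which together with $c$ generate $\pi_1(W^c_i)$.

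A \emph{position} is a decomposition of $\Sigma$ into marked pieces, together with a conjugate of $\rho$ on each piece. We require that the pieces are $W_{i_0}^c$ for one index $i_0$ and $W_i$ for $i\neq i_0$, and that their holes are paired in the same way as in the minimizer. The \emph{size} of a position is $\eps=\|c^0\|$. Its \emph{error} is the largest distance between a generator and its limit value, where the limit value of $c$ is $I$. Each $\rho_j$ defines a position, and the errors of these positions tend to $0$.

\begin{lemma}\label{shrink}
There are constants $d,\theta,K>0$, depending only on the $\sigma_i$, with the following property. Consider a position of error at most $d$ in which
\begin{enumerate}[(a)]
\item $W_{i_0}$ is positive and no small node is longer than $c$;
\item $W_{i_0}$ has no small hole, and $c^0/\eps$ is within $\theta$ of a negative nilpotent.
\end{enumerate}
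Then there is a position of size at most $\eps/2$ that satisfies (a). In passing to it, each generator moves by at most $K\eps$, and the logarithm of the length of each node changes by at most $K\eps$.
\end{lemma}
\begin{proof}
The negative nilpotents of norm one form a circle. By compactness, it suffices to treat the directions in a small neighborhood of one of them, say $-N_u$. The image of $\sigma=\sigma_{i_0}$ is a lattice. If $u$ is not fixed by a parabolic element of it, Lemma \ref{hedlund} gives $h$ such that $\sigma(h)u$ is as short as we like. The push of $c$ along $h$ then has the required properties.

Otherwise, after a fixed push, we may assume that $u$ is fixed by $\sigma(A)$, where $A$ is a loop around a hole of $W_{i_0}$ and $A'=cA$ is simple. This changes the size by a bounded factor. Use the normal form $A'=\exp H_t$, and take $X=c^0$. If $d$ and the neighborhood are small enough, then $t$ and $(|m|+\sqrt\Delta)/\eps$ are as small as we like.
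\smallskip

\emph{Case 1: $c$ has a fixed point in $J_t$.} By Lemma \ref{twist}, a power of the Dehn twist along $A'$ reduces the size to at most $\eps/2$. In this piece, the loops outside the pair of pants bounded by $c,A,A'$ are unchanged. Since $A=c^{-1}A'$, all generators move by $O(\eps)$. The nodes and the other pieces are unchanged.
\smallskip

\emph{Case 2: the fixed points $z_1,z_2$ of $c$ lie outside $J_t$.} Then $Q_c(z,1)=b(1-z/z_1)(1-z/z_2)$, with $b=O(\eps)$ and $|1/z_i|\leqslant t$. Therefore
\[
\sqrt\Delta=O(t\eps),\qquad m=O(t^2\eps),\qquad \tr A=\tr(c^{-1}A')=\tr A'+O(t^2\eps).
\]
Here $t>0$, because $A'$ is a curve. It follows that $\ell(A)=2t(1+O(\eps))$ and $\ell(c)=O(t\eps)$. So $A$ is a node that is longer than $c$. By (a) it is not small, and by Lemma \ref{fold} the piece $W$ on its other side is positive.

By irreducibility $A'$ does not fix $z_1$, so it moves $z_1$ backward. By \eqref{eig}, so does $A$. In the frame of $W$, the loop around this hole is $A^{-1}$, and it has a normal form $\exp H_{t'}$. It moves the fixed point $z_1$ of $c$ forward, so in that frame $c$ has a fixed point in $J_{t'}$. Moreover,
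\[
|\tr(c^0A)|=\big|\tr A'-\tfrac12\tr c\tr A\big|=O(t^2\eps).
\]
By Lemma \ref{twist}, after a power of the Dehn twist along $A$, the size of $c$ in the frame of $W$ is $O(t\eps)$. This is at most $\eps/2$. We now replace the node $A$ by $A'$, which transfers $c$ to $W$. In both frames the generators move by $O(\eps)$. Only one node has changed, it is not small, and its length is multiplied by $1+O(\eps)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{bowditch}}]
Take a good minimizer. If it has no small hole, then all pieces have the same sign by Lemma \ref{fold}. By additivity $|e(\rho)|=-\chi$, so $\rho$ is Fuchsian.

Otherwise choose $c$ as above. For large $j$, start from the position given by $\rho_j$, of size $\eps_j$, and apply Lemma \ref{shrink} as long as (b) holds. The sizes decrease geometrically, so the error grows by at most $2K\eps_j$ in total. Suppose that the process stops for infinitely many $j$. The final positions then give a convergent sequence on a positive piece which contradicts part (1) or (2) of Proposition \ref{small}. So for some $j$ the process never stops, and the size tends to $0$.

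It follows that $\ell(c)=0$. Thus $c$ is a puncture, and by its choice there are no small nodes. All pieces are then positive, by Lemma \ref{fold}. By Proposition \ref{small}, the small holes are exactly the negative punctures. Additivity gives $e(\rho)=-\chi-p_-$.

Along the infinite process the frames stay bounded, and the lengths of the nodes stay in a compact subset of $(0,\infty)$. The gluing of the two frames at a node is therefore bounded modulo Dehn twists. So a sequence in the orbit of $[\rho]$ converges to a representation of $\pi_1(\Sigma)$ that is trivial on $c$. If there were a second negative puncture, then by \eqref{trN} a curve enclosing the two would have trace in $(-2,2]$ far along this sequence. Hence $p_-=1$, and $\rho$ is exceptional.
\end{proof}

The last limit factors through the surface with $c$ filled in, and there it has maximal Euler class. We record this for later use.

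\begin{lemma}\label{accum}
Let $g\geqslant2$, $p_-=1$ and $n=-\chi-1$. The orbit of every $\rho$ as in Theorem \ref{bowditch} accumulates, up to conjugation, on a positive Fuchsian representation of $\overline\Sigma$.\qed
\end{lemma}

\section{The exceptional components fiber over Teichm\"uller space}\label{sec_exc}

We now prove Theorem \ref{exception}. By symmetry we take $p_-=1$ and $n=-\chi-1$. Let $v$ be the negative puncture, with loop $c$, and let $\rho$ be generic. By Lemma \ref{extremal}, $\rho$ is totally hyperbolic. In any pants decomposition, the pair of pants containing $v$ has $e\leqslant0$, and the others have $e\leqslant1$. Since $n=-\chi-1$, all these are equalities. Thus a pair of pants has $e=0$ if it contains $v$, and is positive Fuchsian otherwise.

\subsection{Moving a curve across the puncture}

Fix a curve $\bar\gamma$ in $\overline\Sigma$. Let $\mathcal G$ be the graph whose vertices are the curves $\gamma$ in $\Sigma$ that become isotopic to $\bar\gamma$. The edges at $\gamma$ are the isotopy classes of simple arcs $\alpha$ from $v$ to $\gamma$. Such an edge leads to the curve $\gamma'$ obtained by moving $\gamma$ across $v$ along $\alpha$. The graph is connected, since a generic isotopy in $\overline\Sigma$ crosses $v$ finitely often. (It is in fact a tree \cite{KLS}.) Put
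\[
q(\alpha)=\tr\gamma'-\tr\gamma .
\]
Normalize $c=I-N_{e_1}$, which acts by $z\mapsto z-1$. For an arc $\alpha$ from $v$ to a hole, let $\gamma_\alpha$ be the loop around that hole, based along $\alpha$. Let $I_\alpha$ be the set where $Q_{\gamma_\alpha}\leqslant0$. It is a closed interval of $\R\cup\{\infty\}$, or a point if the hole is a puncture. By irreducibility, $\infty$ is not an endpoint of it.

For an edge $\alpha$, the pair of pants around $\alpha$ has $e=0$, so $q(\alpha)=Q_{\gamma_\alpha}(e_1)\neq0$ by \eqref{trN}. Thus $q(\alpha)<0$ if and only if $\infty\in I_\alpha$. The Euclidean distance between the endpoints of $I_\alpha$ is
\begin{equation}\label{width}
2\sinh(\ell(\gamma)/2)\,/\,|q(\alpha)| .
\end{equation}

\begin{lemma}\label{convex}
If $\alpha$ and $\beta$ are distinct edges at $\gamma$ and $q(\alpha)<0$, then $q(\beta)\geqslant|q(\alpha)|$.
\end{lemma}
\begin{proof}
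By \eqref{width}, it suffices to show that a translate of $I_\beta$ lies in the complement of $I_\alpha$.

Let $Y$ be the component of $\Sigma\setminus\gamma$ that contains $v$, and let $\overline Y$ be $Y$ with $v$ filled in. Fix an ideal triangulation of $\overline Y$ whose vertices are its holes, and lift it to the universal cover. Each lifted triangle $T$ determines an isotopy class of this triangulation in $Y$, by moving $v$ along a path into $T$. The puncture $v$ is then joined to the three vertices of its triangle by three arcs, the \emph{corner arcs} of $T$. Homotopic simple arcs are isotopic, so every simple arc from $v$ to $\gamma$ is a corner arc of some $T$.

Going counterclockwise around $v$, the corner arcs of $T$ give intervals $I_i$, $i\in\mathbb Z$, with $I_{i+3}=I_i-1$.
\smallskip

\emph{Step 1: any three consecutive intervals are disjoint and positively ordered.} They correspond to the vertices of an embedded triangle in $Y$ that does not contain $v$. Each side of this triangle is essential in $\overline Y$. So it spans, with its end holes, a pair of pants not containing $v$. That pair of pants is positive Fuchsian, which gives disjointness. Next, extend the triangle to an ideal triangulation of $Y$ in which $v$ lies in a self-folded triangle. The latter has vertices $(\infty,x,x-1)$, so it is negative. There are $-2\chi(Y)$ triangles and $e(\rho|_{\pi_1(Y)})=-\chi(Y)-1$. By (E3), all the other triangles are positive.
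\smallskip

\emph{Step 2: each $T$ has one arrow.} Let $G_i$ be the open arc from $I_i$ to $I_{i+1}$ in the forward direction. Exactly one of
\[
I_0,\ G_0,\ I_1,\ G_1,\ I_2,\ G_2
\]
contains $\infty$. At least one does, because together they form a forward path from a point $x$ to $x-1$. At most one does, because up to shifting indices by $3$ any two of them occur in a string $I_i,G_i,I_{i+1},G_{i+1},I_{i+2}$, whose terms are disjoint by Step 1. We say that $T$ \emph{points to} the corresponding vertex or side.

If $T$ points to the vertex $I_0$, its \emph{span} is the complement of $I_0$. If $T$ points to the side $G_0$, then $I_1<I_2<I_0-1$ in $\R$, and its span is $[\min I_1,\max I_0]$. In both cases the span contains a translate of each interval of $T$ that omits $\infty$.
\smallskip

\emph{Step 3: adjacent triangles.} Let $T'$ be adjacent to $T$ across the side $G_0$. Its sequence of intervals is $\dots,I_0,I',I_1,I_0-1,I'-1,\dots$ for a new interval $I'$. In $T'$, the common side corresponds to the arc from $I_1$ to $I_0-1$.

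If $\infty\notin I_0\cup G_0\cup I_1$, then $I_0<I_1$ in $\R$, so this arc contains $\infty$. In this case $T'$ points to the common side.

If instead $\infty\in G_0$, then $\infty$ lies between $I_0$ and $I'$, or in $I'$, or between $I'$ and $I_1$. The span of $T'$ is respectively $[\min I',\max I_0]$, the complement of $I'$, or $[\min I_1,\max I']$. Each of these contains the span of $T$. So spans increase along arrows.
\smallskip

The triangles that have $\alpha$ as a corner arc form a line $L$ in the dual tree, and they all point to the vertex $I_\alpha$. By Step 3 and induction on the distance to $L$, every other triangle points towards $L$. Take a triangle with corner arc $\beta$ and follow the arrows to $L$. A translate of $I_\beta$ lies in the first span, and hence in the last one, which is the complement of a translate of $I_\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{exception}}

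Let $\sigma$ be a positive Fuchsian representation of $\overline\Sigma$, and suppose that the generic representation $\rho$ is close to $\sigma$. The proof of Lemma \ref{shrink} applies to the single piece $\Sigma$ with limit $\sigma$. Condition (b) always holds, since $c$ is a negative parabolic, and Case 2 does not occur, since there are no nodes.

We obtain mapping classes $\phi_k$, with $\phi_0$ the identity, such that $\rho\circ\phi_k$ converges to a representation $\rho_\infty$ with $\rho_\infty(c)=I$. By (E1) and (E2), $\rho_\infty$ is positive Fuchsian on $\overline\Sigma$. It tends to $\sigma$ as $\rho$ tends to $\sigma$. Each $\phi_k^{-1}\phi_{k+1}$ is either one of finitely many pushes of $v$, or a power of the Dehn twist along one of finitely many curves that enclose $v$ and one other puncture. All these classes act trivially on $\overline\Sigma$, so they act on $\mathcal G$.

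Let $t_\infty=\tr\rho_\infty(\bar\gamma)$. We claim that
\begin{equation}\label{inf}
\inf_{\gamma\in\mathcal G}\tr\rho(\gamma)=t_\infty .
\end{equation}
Choose a finite connected subgraph $\mathcal G_0$ with at least one edge. We require it to contain a vertex together with its images under the finitely many pushes and, for each of the twisting curves, a vertex disjoint from that curve. Then $\phi_k\mathcal G_0$ meets $\phi_{k+1}\mathcal G_0$, so $U_k=\bigcup_{i\geqslant k}\phi_i\mathcal G_0$ is connected. The traces on $U_k$ tend uniformly to $t_\infty$. So the infimum is at most $t_\infty$, and $U_k$ contains edges on which $|q|$ is arbitrarily small.

Suppose that some vertex has trace less than a number $t<t_\infty$. Choose $k$ such that all traces on $U_k$ exceed $t$. By Lemma \ref{convex}, each vertex has at most one descending edge, so it starts a unique maximal descending path. The paths of adjacent vertices merge, hence all these paths merge. So the path of each vertex of $U_k$ crosses the level $t$. Since $U_k$ is connected, all these paths cross it along the same edge $\alpha_0$.

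By Lemma \ref{convex}, $|q|$ does not increase along a descending path, and at each vertex it is smallest on the descending edge. Therefore every edge of $U_k$ has $|q|\geqslant|q(\alpha_0)|>0$. This contradiction proves \eqref{inf}.

Thus $\Pi(\rho)=[\rho_\infty]$ has the stated lengths. By Lemma \ref{accum}, any generic $\rho$ can be moved close to some $\sigma$ by a mapping class, so $\Pi(\rho)$ exists for all generic $\rho$. A hyperbolic structure is determined by the lengths of its simple closed curves. Hence $\Pi(\rho)$ is unique, and the formula shows that $\Pi$ is measurable and equivariant.

Finally, every $\sigma$ is a limit of representations in our component. To see this, replace $\sigma(c)$ by a negative parabolic close to $I$, and correct one handle using Lemma \ref{comm}. So each neighborhood of $\sigma$ gives a non-empty open subset of $\Mns$. Since $\Pi(\rho)\to[\sigma]$ as $\rho\to\sigma$, the preimage of every neighborhood of $[\sigma]$ has positive measure.\qed

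\section{The remaining extremal components are ergodic}\label{sec_ext}

In this section we prove Proposition \ref{ext}. Let $g\geqslant2$, $p_-\geqslant2$ and $n=-\chi-p_-$. Call a curve \emph{special} if it bounds a disc with exactly two punctures, both negative. For a special curve $\gamma$, let $\mathcal E_\gamma\subset\Mns$ be the open set where $\gamma$ is elliptic.

\begin{lemma}\label{local}
Every bounded $\MCG(\Sigma)$-invariant measurable function $F$ is locally constant almost everywhere on $\mathcal E_\gamma$.
\end{lemma}
\begin{proof}
Write $\gamma=c_1c_2$ with $c_i=I-N_{u_i}$. Each class in $\mathcal E_\gamma$ has a unique representative with $u_1=\sqrt\lambda\,e_1$ and $u_2=\sqrt\lambda\,e_2$, where $0<\lambda<2$. It is determined by $\lambda$ and by the images of the \emph{outer} loops, those on the other side of $\gamma$. We have $\tr\gamma=2-\lambda^2$. The matrix
\[
S=\lambda^{-1}(I-\gamma)=\begin{bmatrix}\lambda&1\\-1&0\end{bmatrix}
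\]
commutes with $\gamma$ and sends $u_2$ to $u_1$.

Fix $[\rho]\in\mathcal E_\gamma$. Call a smooth function near $[\rho]$ \emph{admissible} if its Hamiltonian vector field annihilates $F$ as a distribution. It suffices to show that the differentials of admissible functions span the cotangent space at $[\rho]$. Let $\xi$ be a tangent vector that they all annihilate. Call a quantity \emph{stationary} if its derivative along $\xi$ vanishes. By Lemma \ref{flow}, $\lambda$ is stationary, and so are $u_1$, $u_2$, $\gamma$ and $S$.

Let $h$ be a simple outer loop such that $\gamma$, $h$ and $\gamma h$ bound a pair of pants. We claim that
\begin{equation}\label{crit}
h\text{ is stationary if }\ |\tr h-\tr(\gamma h)|>2\lambda .
\end{equation}
The loop $\beta=c_1h^{-1}c_2h$ is a special curve. By \eqref{trN} its trace is $2-Q_{hS}(u_2)^2$. The twist flow $\Phi_\tau$ along $\gamma$ conjugates $h$ by a rotation $R_\tau$ that commutes with $S$. Hence
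\[
(\tr\beta)\circ\Phi_\tau=2-Q_{hS}(R_\tau^{-1}u_2)^2 .
\]
The inequality in \eqref{crit} says that $hS$ is hyperbolic, so $Q_{hS}$ changes sign. Thus $0<|Q_{hS}(R_\tau^{-1}u_2)|<2$ for $\tau$ in some interval, and there $\beta$ is elliptic at $\Phi_\tau[\rho]$. The map $\Phi_\tau$ preserves $F$ and the symplectic form. By Lemma \ref{flow} for $\beta$, the functions $(\tr\beta)\circ\Phi_\tau$ are therefore admissible for these $\tau$. It follows that $Q_{hS}$, and hence $(hS)^0$, is stationary. As $\det(hS)=1$ and $\tr(hS)\neq0$, the matrix $h$ is stationary. This proves \eqref{crit}.

Now let $\delta$ be a non-separating simple outer loop, oriented so that $A=\gamma\delta$ is simple. By Lemma \ref{extremal}, $A$ is hyperbolic. The outer surface contains a handle disjoint from the pair of pants bounded by $\gamma,\delta,A$, and this handle is Fuchsian. So it contains a hyperbolic simple loop $h$ that does not commute with $A$, such that $\gamma,\delta,h$ are consecutive boundary loops of a four-holed sphere.

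For every $N$, the loops $\gamma$, $h_N=A^NhA^{-N}$ and $\gamma h_N$ bound a pair of pants. The trace of $h_N$ is constant. In an eigenbasis of $A$, both off-diagonal entries of the elliptic element $\gamma$ are non-zero, and at least one off-diagonal entry of $h$ is non-zero. So $|\tr(\gamma h_N)|\to\infty$ as $N\to+\infty$ or as $N\to-\infty$. By \eqref{crit}, $h_N$ is stationary for four consecutive values of $N$.

Let $x$ be a fixed point of $h$ that is not fixed by $A$. Then four consecutive points $A^Nx$ are distinct and stationary. A M\"obius map is determined by three points, so $A$ is stationary, and hence so is $\delta$. The loops $\delta$ generate the fundamental group of the outer surface. Therefore $\xi=0$.
\end{proof}

\begin{lemma}\label{conn}
Each $\mathcal E_\gamma$ is connected, and any two of these sets intersect.
\end{lemma}
\begin{proof}
Choose standard generators $a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_p$ with $\gamma=c_1c_2$. Let $y$ denote the tuple of images of all generators other than $a_1$ and $b_1$. Put
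\[
w(y)=\mathbf z^n\Big(\prod_{i\geqslant2}[\tilde a_i,\tilde b_i]\prod_i\tilde c_i\Big)^{-1}.
\]
A representation with Euler class $n$ is such a tuple together with a solution of $[\tilde a_1,\tilde b_1]=w(y)$. By Lemma \ref{extremal}, $w(y)\in\Omega$ for every representation in our component. By Lemma \ref{comm}, it suffices for the first statement to prove that the following set $\mathcal Y$ is connected. It consists of the tuples $y$ whose $c_i$ are parabolic of sign $s_i$, with $w(y)\in\Omega$ and $0<|\det(u_1,u_2)|<2$.

Given $y\in\mathcal Y$, replace each negative parabolic $I-N_{u_i}$ by $I-\tau N_{u_i}$, and let $\tau$ decrease from $1$ to $0$. Then $w(y)$ decreases in the pointwise order, while $\rot w(y)\geqslant1$ by \eqref{rot}. So $w(y)$ stays in $\Omega$. The determinant is multiplied by $\tau$, so the path stays in $\mathcal Y$ for $\tau>0$.

At $\tau=0$ the tuple extends to a representation of the surface with all negative punctures filled in, and this representation has maximal Euler class. So the endpoint belongs to the connected set $\mathcal Y_0$ of tuples that come from positive Fuchsian representations of that surface. Join any two endpoints by a path in $\mathcal Y_0$. Along this compact path, the condition $w(y)\in\Omega$ persists for all sufficiently small vectors $u_i$. The small non-zero vectors $u_i$, taken up to sign and subject to $\det(u_1,u_2)\ne0$, form a connected set. Hence $\mathcal Y$ is connected.

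For the second statement, take a generic representation in our component. Deform it as above, correcting $a_1$ and $b_1$ continuously by Lemma \ref{comm}. Alternatively, start from a Fuchsian representation of the filled surface, insert small vectors $u_i$ in general position, and correct $a_1$ and $b_1$ slightly. With the second construction, each of two given special curves has trace $2-\det(u,u')^2$ for small non-parallel vectors $u$ and $u'$. So both curves are elliptic.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{ext}}]
By Theorem \ref{bowditch}, every generic class in $\Mns$ has an elliptic curve. By Lemma \ref{extremal}(2), it then lies in some $\mathcal E_\gamma$. So the countably many sets $\mathcal E_\gamma$ cover almost all of $\Mns$. By Lemmas \ref{local} and \ref{conn}, a bounded invariant measurable function is almost everywhere equal to one and the same constant on all of them.
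\end{proof}

\end{document}
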